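\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{si}[thm]{Situation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sS}{{\rm S}}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\NEXP}{\mathsf{NEXP}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The complexity of Hurwitz's realization problem in fixed multiplicity}
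\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hurwitz asked which numerical semigroups are {\it Weierstrass semigroups} of pointed algebraic curves. The partial answers available in fixed multiplicity take the form of linear inequalities and congruences among generators. We prove that no complete answer of this kind exists. There is an integer $m$ such that every set in $\NP$, for instance the set of primes, is the set of positions of the Weierstrass semigroups along some line of semigroups of multiplicity $m$. Recognizing Weierstrass semigroups of multiplicity $m$ from their generators is $\NEXP$-hard, hence impossible in polynomial time, and no algorithm decides whether a given line contains one. The same statements hold for realizability by cyclic covers of degree $m/2$ of hyperelliptic curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

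The pole orders at $p$ of the functions regular elsewhere on a smooth pointed curve $(C,p)$ form its {\it Weierstrass semigroup} $\sS(C,p)$. Hurwitz \cite{Hu} asked which numerical semigroups are {\it realizable} in this way, and Buchweitz \cite{Bu} showed that some are not. A natural way to organize the problem is by the {\it multiplicity} $m$, the least positive element of the semigroup. Semigroups of multiplicity $m$ are the lattice points of a polyhedron, and one hopes to describe the realizable ones for each $m$ in turn. In this paper we show that for a suitable $m$ the realizable points encode arbitrary computations.

\medskip
Our argument has two halves. The first, in sections~\ref{sec:profiles} and \ref{sec:equations}, is geometric. It converts any system of polynomial equations in rational functions of prescribed degrees into a realization problem whose multiplicity does not depend on those degrees. The second, in section~\ref{sec:computation}, shows that one such system can simulate a Turing machine for a number of steps that grows with the degrees. The computation is written on the torsion points of an elliptic curve.

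\medskip
All semigroups of multiplicity at most $5$ are realizable \cite{Ma,Ko1,Ko2}, as are those of small weight or effective weight \cite{EH,Pf}. Komeda \cite{Ko3} found non-realizable semigroups of multiplicities $8$ and $12$, and Eisenbud and Schreyer \cite{ES} recently found infinite families of them in multiplicity $6$. Cotterill, Pflueger and Zhang \cite{CPZ} studied realizability by cyclic covers of hyperelliptic curves. They reduced it, for reduced branch divisors, to a question about {\it multiplication profiles} in hyperelliptic Jacobians, and in degree three they answered this by linear inequalities and a parity condition. For the coarser problem of realizing scrollar invariants, Vakil and Vemulapalli \cite{VV} conjecture a polyhedral answer in each degree. Realizability of any single semigroup is decidable by Pinkham's theorem \cite{Pi}, so what is at stake is the existence of a usable criterion.

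\medskip
Call $(\sS_n)_{n\in\NN^r}$ a {\it linear family} if its members share a multiplicity $m$ and their least elements in each class modulo $m$ are affine functions of $n$. Put $\|n\|=1+n_1+\dots+n_r$. We prove the following.

\begin{thm}\label{thm:main1}(Section~\ref{sec:conclusion}.)
Suppose $A\subset\NN^r$ is accepted by a nondeterministic Turing machine in time $O(\|n\|^{1/4})$, the input $n$ being written in binary. Then there is a linear family $(\sS_n)_{n\in\NN^r}$ such that $\sS_n$ is a Weierstrass semigroup if and only if $n\in A$.
\end{thm}

The time bound is exponential in the length of the input, so it is satisfied by every set in $\NP$. Applying the theorem to a universal machine gives a single multiplicity that exhibits all of these sets.

\begin{thm}\label{thm:main2}(Section~\ref{sec:conclusion}.)
There are an integer $m$ and a linear family $(\sS_{e,n})_{(e,n)\in\NN^2}$ of multiplicity $m$ with the following properties.
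\begin{enumerate}
\item For every $A\subset\NN$ in $\NP$ there is an $e$ such that $\sS_{e,n}$ is a Weierstrass semigroup if and only if $n\in A$.
\item Deciding whether $\sS_{e,n}$ is a Weierstrass semigroup, given its generators in binary, is $\NEXP$-hard. The problem therefore lies in neither $\NP$ nor $\mathsf{coNP}$. Moreover, for some $c>0$ no algorithm solves it in time $O(g^c)$, where $g$ is the genus.
\item No algorithm decides, given $e$, whether $\sS_{e,n}$ is a Weierstrass semigroup for some $n$.
\item Every Weierstrass semigroup in the family is realized by a cyclic cover of degree $m/2$ of a hyperelliptic curve, at a totally ramified point lying over a Weierstrass point.
\end{enumerate}
\end{thm}

None of these statements depends on an unproved hypothesis from complexity theory. Since inequalities and congruences can be checked in polynomial time, we obtain:

\begin{cor}
For this $m$, no finite Boolean combination of polynomial inequalities and congruences in the standard basis characterizes the Weierstrass semigroups of multiplicity $m$. The same is true of those realized by cyclic covers as in Theorem~\ref{thm:main2}(4).
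\end{cor}

We use several ideas of others. Recovering a cover from a semigroup is the method of St\"ohr and Torres \cite{To1,To2}, and the dictionary between semigroups and degrees of reduced divisors comes from \cite{CPZ}. Our encoding of arithmetic is in the tradition of von Staudt and Mn\"ev; see \cite{Va}. Defining integers through endomorphisms of an elliptic curve is due to Denef \cite{De}, and height comparisons are used for a similar purpose over $\QQ$ in \cite{GPV}. The simulation of machines by tiles goes back to Wang and Berger \cite{Be}, and aperiodic tiles are used to control periods in \cite{JV}.

\subsection*{Roadmap}
Section~\ref{sec:background} reviews double covers and reduced divisors. In section~\ref{sec:profiles}, {\bf Theorem~\ref{thm:tower}} identifies the realization problem for certain semigroups with a question about subset sums in a hyperelliptic Jacobian. {\bf Theorem~\ref{thm:mask}} deduces that Hurwitz's problem contains every system of linear relations among divisor classes of prescribed reduced degrees. In section~\ref{sec:equations} we express polynomial identities by such relations, arriving at the universality statement {\bf Theorem~\ref{thm:universal}}. {\bf Theorem~\ref{thm:computation}} of section~\ref{sec:computation} translates computations into equations, and section~\ref{sec:conclusion} combines the two halves. Appendix~\ref{app:height} contains a height estimate, and Appendix~\ref{app:tiles} the tile set that we need.

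\subsection*{Conventions}
We work over $\CC$. Curves are smooth, projective and connected. We write $\NN=\{0,1,\dots\}$ and $[k]=\{1,\dots,k\}$, except that on an elliptic curve $[k]$ is multiplication by $k$. The degree of a rational function is that of its polar divisor $(f)_\infty$; constants have degree zero. For the standard facts of complexity theory we refer to \cite{AB}.

\section{Background}\label{sec:background}

\subsection{Weierstrass sets and double covers}
The {\it standard basis} of a numerical semigroup of multiplicity $m$ consists of its least positive elements in the $m$ classes modulo $m$. It generates the semigroup. For a line bundle $L$ of degree zero on a pointed curve $(C,p)$ of genus $g$, let
\[
\sS(L)=\{n\in\ZZ: h^0(L(np))>h^0(L((n-1)p))\}.
\]
By Riemann--Roch this is a subset of $\NN$ with exactly $g$ gaps, and $\sS(\mO_C)=\sS(C,p)$.

We use the Castelnuovo--Severi inequality \cite[Thm.~3.11.3]{St}: if a function field of genus $g$ is generated by two subfields of genera $g_1,g_2$ and indices $n_1,n_2$, then $g\le n_1g_1+n_2g_2+(n_1-1)(n_2-1)$.

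\begin{lem}\label{lem:double}
Let $\pi:(C',p')\to(C,p)$ be a double cover ramified at $p'$. Write $\pi_*\mO_{C'}=\mO_C\oplus A^{-1}$, and put $\delta=\deg A$ and $M=A^{-1}(\delta p)$. Then:
\begin{enumerate}
\item $g(C')=2g(C)-1+\delta$;
\item every function on $C'$ of degree less than $\delta$ is pulled back from $C$;
\item $\sS(\pi^*L)=2\sS(L)\cup\big(2\sS(L\otimes M)+2\delta-1\big)$ for every $L$ of degree zero on $C$.
\end{enumerate}
Here $2\sS=\{2s:s\in\sS\}$.
\end{lem}

\begin{proof}
Item (1) is Riemann--Hurwitz, and (2) follows from it by Castelnuovo--Severi. For (3), apply the projection formula to
\[
\pi_*\mO_{C'}(np')=\mO_C(\lfloor \tfrac n2\rfloor p)\oplus A^{-1}(\lfloor\tfrac{n+1}2\rfloor p),
\]
which is the degree-two case of \cite[Prop.~2.8]{CPZ}.
\end{proof}

\subsection{Reduced divisors}
Throughout, $(B,q)$ denotes a hyperelliptic curve $y^2=\varphi(t)$, with $\varphi$ monic and squarefree of degree $2\ga+1$, marked at infinity. Its involution is $\iota$. An effective divisor $U$ on $B\setminus\{q\}$ is {\it semi-reduced} if it dominates no fiber $P+\iota P$, and {\it reduced} if in addition $\deg U\le\ga$. Its {\it polynomial} is the monic $u(t)$ whose roots are the $t$-coordinates of the points of $U$, with multiplicities. A polynomial in $t$ that vanishes along a semi-reduced $U$ is divisible by $u$.

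Each $c\in\Jac(B)$ equals $[U-dq]$ for a unique reduced $U$ \cite{Mu}. We call $\ep(c)=d$ the {\it reduced degree} of $c$. It equals $\ga$ on a dense open subset of $\Jac(B)$. For $0\le d\le\ga$ put
\[
W_\ga(d)=(d+2\NN)\cup(2\ga+1-d+2\NN).
\]
This set has $\ga$ gaps in $\NN$ and contains all integers $\ge2\ga$. Note that $W_\ga(\ga)=\ga+\NN$.

\begin{lem}\label{lem:reduced}
Let $c,c'\in\Jac(B)$ have reduced divisors $U,U'$, of degrees $d,d'$ and with polynomials $u,u'$.
\begin{enumerate}
\item $\sS(c)=W_\ga(d)$.
\item If $d+d'\le\ga$, then $\ep(c+c')=d+d'$ if and only if $U+U'$ is semi-reduced. In that case it is the reduced divisor of $c+c'$.
\item If $d+d'\le\ga$, then $\gcd(u,u')=1$ if and only if $\ep(c+c')=\ep(c-c')=d+d'$.
\item The functions with polar divisor $(2\ga+1)q$ are, up to scalars, the functions $y-b(t)$ with $\deg b\le\ga$. Their divisors of zeros are semi-reduced.
\end{enumerate}
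\end{lem}

\begin{proof}
By uniqueness of reduced divisors, $\min\sS(c)=d$. Multiplication by $t$ shows that $\sS(c)+2\subset\sS(c)$, and counting gaps gives (1). Deleting a fiber from a divisor preserves its class in $\Jac(B)$ and lowers its degree; this gives (2). The class $-c'$ is represented by $\iota U'$, so (3) follows from (2). For (4), the functions regular off $q$ form the ring $\CC[t]\oplus\CC[t]y$, in which $y-b$ is not divisible by any $t-t_0$.
\end{proof}

\section{Weierstrass-realizability via joint profiles}\label{sec:profiles}

\subsection{Towers of double covers}

\begin{defn}
Given $c_1,\dots,c_k\in\Jac(B)$ and $T\subset[k]$, put $c_T=\sum_{i\in T}c_i$. The function $T\mapsto\ep(c_T)$ is the {\it joint profile} of $c_1,\dots,c_k$.
\end{defn}

When $c_i=2^{i-1}c$, this is a truncation of the multiplication profile of $c$ studied in \cite{CPZ}.

\begin{si}\label{si:tower}
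Fix $k\ge1$ and $\ga\ge2$, and put $m=2^{k+1}$ and $\delta_i=(16m)^i\ga$. Let $\ep$ be a function from subsets of $[k]$ to $\{0,\dots,\ga\}$ with $\ep(\emptyset)=0$. For $0\le j\le k$ and $T\subset[j]$, set
\[
o_j(T)=\sum_{i\in T}2^{j-i}(2\delta_i-1),\qquad
\sS_j(\ep)=\bigcup_{T\subset[j]}\big(2^jW_\ga(\ep(T))+o_j(T)\big).
\]
\end{si}

If $i$ is the largest element of the symmetric difference of $T$ and $T'$, then
\begin{equation}\label{eq:valuation}
o_j(T)-o_j(T')\text{ is an odd multiple of }2^{j-i}.
\end{equation}
So the $o_j(T)$ represent each class modulo $2^j$ once. Hence $\sS_j(\ep)$ determines $\ep$ on subsets of $[j]$, while its number of gaps is independent of $\ep$.

\begin{thm}\label{thm:tower}
In Situation~\ref{si:tower}, the following are equivalent:
\begin{enumerate}
\item $\sS_k(\ep)$ is a Weierstrass semigroup;
\item $\ep$ is a joint profile on some $(B,q)$ of genus $\ga$;
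\item $\sS_k(\ep)=\sS(C,p)$ for a cyclic cover $(C,p)\to(B,q)$ of degree $2^k$, totally ramified at $p$.
\end{enumerate}
\end{thm}

\begin{proof}
By a {\it tower} of height $j$ with classes $c_1,\dots,c_j\in\Jac(B)$ we mean a chain of double covers
\[
(C_j,p_j)\to\dots\to(C_0,p_0)=(B,q),
\]
ramified at the marked points, whose $i$th step has $\delta=\delta_i$ and $M=\rho_{i-1}^*c_i$ in the notation of Lemma~\ref{lem:double}. Here $\rho_i:C_i\to B$ is the composite. The genera satisfy $g_0=\ga$ and $g_i=2g_{i-1}-1+\delta_i$, so $\delta_i\le g_i\le2\delta_i$. Lemmas~\ref{lem:double}(3) and \ref{lem:reduced}(1) give, by induction on $j$,
\begin{equation}\label{eq:tower}
\sS(\rho_j^*c)=\bigcup_{T\subset[j]}\big(2^jW_\ga(\ep(c+c_T))+o_j(T)\big)\qquad(c\in\Jac(B)).
\end{equation}

\medskip
$(2)\Rightarrow(3)$. Put $L_0=\mO_B$ and $L_i=c_i^{-1}(2^{1-i}\delta_iq)$. The bundles $L_i^2\otimes L_{i-1}^{-1}$ have degree greater than $2\ga+2$. We may therefore choose pairwise disjoint divisors $D_i\in|L_i^2\otimes L_{i-1}^{-1}|$ without multiple points, with $q\in D_1$. Let $C_i\to C_{i-1}$ be the double cover with $A=\rho_{i-1}^*L_i$ branched along $R_{i-1}+\rho_{i-1}^*D_i$. Here $R_0=0$, and for $i>1$ the divisor $R_{i-1}\in|\rho_{i-1}^*L_{i-1}|$ is the ramification divisor of the previous step. The branch divisor contains $p_{i-1}$, and has no multiple points because $\rho_{i-1}$ is branched only over $D_1+\dots+D_{i-1}$. This is a tower with classes $c_i$, and \eqref{eq:tower} with $c=0$ gives $\sS(C_k,p_k)=\sS_k(\ep)$.

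The $i$th step adjoins a function $y_i$ with $y_i^2=y_{i-1}h_i$, where $y_0=1$ and $h_i\in\CC(B)$. Thus $y_k$ generates $\CC(C_k)$ over $\CC(B)$ and $y_k^{2^k}\in\CC(B)$. So $\rho_k$ is cyclic. Taking all $c_i=0$ also shows that $\sS_j(\ep)$ has $g_j$ gaps for every $\ep$.

\medskip
$(3)\Rightarrow(1)$ is trivial.

\medskip
$(1)\Rightarrow(2)$. We show by induction on $j$ that any $(C_j,p_j)$ with semigroup $\sS_j(\ep)$ is the top of a tower. Comparison with \eqref{eq:tower} then shows that the classes of the tower have joint profile $\ep$. For $j=0$ the semigroup is $\langle2,2\ga+1\rangle$ and the claim is clear.

Let $j\ge1$. The even elements of $\sS_j(\ep)$ form $2\sS_{j-1}(\ep)$. So $\sS_{j-1}(\ep)$ is a semigroup of genus $g_{j-1}$, and contains $2g_{j-1}+1$. Choose functions on $C_j$ with polar divisors $2^{j+1}p_j$ and $(4g_{j-1}+2)p_j$. The index of the subfield they generate divides $2$. If it were $1$, Castelnuovo--Severi would give $g_j\le5mg_{j-1}<\delta_j$, which is false. We thus obtain a double cover $(C_j,p_j)\to(C_{j-1},p_{j-1})$ ramified at $p_j$. By Lemma~\ref{lem:double}, its base has semigroup $\sS_{j-1}(\ep)$, it has $\delta=\delta_j$, and its bundle $M$ satisfies
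\[
\sS(M)\supset2^{j-1}W_\ga(\ep(\{j\})).
\]
By induction $C_{j-1}$ is the top of a tower. It remains to see that $M$ is pulled back from $B$.

The bundle $\Lambda=M(2^j\ga p_{j-1})$ has at least $\ga+1$ independent sections, by the inclusion above. Its degree $2^j\ga$ is less than $\delta_1$. Applying Lemma~\ref{lem:double}(2) at each step of the tower, we find that all ratios of sections of $\Lambda$ lie in $\CC(B)$. So if $Z$ is the base divisor of $\Lambda$, then $\Lambda(-Z)=\rho_{j-1}^*\Lambda'$ with $h^0(\Lambda')\ge\ga+1$. Such a $\Lambda'$ is nonspecial, hence of degree at least $2\ga$. Comparing degrees gives $Z=0$, and $M=\rho_{j-1}^*(\Lambda'(-2\ga q))$.
\end{proof}

\subsection{Prescribing part of a joint profile}
A joint profile records all subset sums, whereas we can control only a few. We now arrange for all the others to be general.

\begin{defn}
A {\it profile problem} is a finite list of relations $\sum_{j=1}^ra_{\rho j}c_j=0$ with $a_{\rho j}\in\ZZ$. It is {\it solvable} for the data $(\ga;e_1,\dots,e_r)$, where $\ga\ge2$ and $0\le e_j\le\ga$, if some $B$ of genus $\ga$ carries classes $c_j$ that satisfy the relations and have $\ep(c_j)=e_j$.
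\end{defn}

\begin{thm}\label{thm:mask}
For each profile problem there are an integer $k$ and numerical semigroups $\sS(\ga;e)$ of multiplicity $2^{k+1}$, one for each choice of data, such that:
\begin{enumerate}
\item $\sS(\ga;e)$ is a Weierstrass semigroup if and only if the problem is solvable for $(\ga;e)$, and it is then realized as in Theorem~\ref{thm:tower}(3);
\item on each class of data modulo $2$, the standard basis of $\sS(\ga;e)$ is an affine function of $(\ga;e)$.
\end{enumerate}
\end{thm}

We need two lemmas.

\begin{lem}\label{lem:semigroup}
In Situation~\ref{si:tower}, let $\mathcal D$ be a family of nonempty subsets of $[k]$, any two of which meet and none of which contains another. Suppose $\ep(T)=\ga$ for all nonempty $T\notin\mathcal D$. Then $\sS_k(\ep)$ is a numerical semigroup of multiplicity $m$.
\end{lem}

\begin{proof}
Write $o=o_k$, and consider elements $2^kw+o(T)$ and $2^kw'+o(T')$ of $\sS_k(\ep)$.

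Suppose $T\cap T'=\emptyset$. We need $w+w'\in W_\ga(\ep(T\cup T'))$. This is clear if $T$ or $T'$ is empty. Otherwise one of them, say $T$, is not in $\mathcal D$, so $w\ge\ga$. If $T'\notin\mathcal D$, then $w+w'\ge2\ga$. If $T'\in\mathcal D$, then $T\cup T'\notin\mathcal D$, and $w+w'\ge\ga$ suffices.

Now suppose $T\cap T'$ has a largest element $i$, and let $o(T'')\equiv o(T)+o(T')$ modulo $2^k$. Reducing modulo $2^{k-i+1}$ and using \eqref{eq:valuation}, we see that $i\notin T''$ and that $T''$ agrees with $T\cup T'$ above $i$. Hence
\[
o(T)+o(T')-o(T'')\ge2\delta_i-m\delta_{i-1}\ge2^k\cdot2\ga ,
\]
and the sum lies in $2^kW_\ga(\ep(T''))+o(T'')$. Finally, $o(T)>m$ for $T\ne\emptyset$, so the multiplicity is $m$.
\end{proof}

Given a profile problem, fix $H\ge4+\max_\rho\sum_j|a_{\rho j}|$. Take {\it principal} variables $\xi_1,\dots,\xi_r$, and for each relation $\rho$ take {\it auxiliary} variables $\xi^+_{\rho h},\xi^-_{\rho h}$ with $h\in[H]$. Let $\Xi$ be the set of $0/1$ assignments on which all the forms
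\[
\la_\rho=\sum_ja_{\rho j}\xi_j+\sum_h\xi^+_{\rho h}-\sum_h\xi^-_{\rho h}
\]
vanish. By the choice of $H$:
\begin{itemize}
\item[$(*)$] any $0/1$ assignment to the principal variables, and to at most two auxiliary variables of each relation, extends to an element of $\Xi$.
\end{itemize}

\begin{lem}\label{lem:01}
A rational linear form $\mu$ taking only the values $0,1$ on $\Xi$ is congruent, modulo the span of the $\la_\rho$, either to zero or to a single variable.
\end{lem}

\begin{proof}
Fix $\rho$, and let $\mu_h^\pm$ be the coefficient of $\xi^\pm_{\rho h}$ in $\mu$. The assignment supported on $\xi^+_{\rho h}$ and $\xi^-_{\rho h'}$ lies in $\Xi$, as does the sum of two such assignments with disjoint supports. So the matrix $(\mu_h^++\mu_{h'}^-)$ has entries in $\{0,1\}$, and no two $1$s differ in both row and column. If the $\mu_h^+$ are not all equal, then every row is constant and exactly one row is nonzero. The same holds for columns if the $\mu_{h'}^-$ are not all equal. In the remaining case the matrix is constant, hence zero.

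After subtracting multiples of the $\la_\rho$, we may therefore assume that $\mu$ involves at most one auxiliary variable of each relation. By $(*)$, the variables occurring in $\mu$ then take the values $0$ and $1$ independently on $\Xi$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mask}]
Put $k=|\Xi|$ and identify $\Xi$ with $[k]$. For each variable $v$, let $T_v$ be the set of assignments in which $v=1$. By $(*)$, these sets are distinct and form a family $\mathcal D$ as in Lemma~\ref{lem:semigroup}. Define $\ep(T_{\xi_j})=e_j$, and $\ep(T_v)=0$ for auxiliary $v$, and $\ep(T)=\ga$ for all other nonempty $T$. Let $\sS(\ga;e)=\sS_k(\ep)$.

Apart from $m$, the standard basis consists of the nonzero numbers among $2^k\ep(T)+o_k(T)$ and $2^k(2\ga+1-\ep(T))+o_k(T)$. These are affine in $(\ga;e)$, and their classes modulo $m$ depend only on the parities of the data. This proves (2). By Theorem~\ref{thm:tower}, item (1) amounts to saying that $\ep$ is a joint profile if and only if the problem is solvable.

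The indicator vectors $1_{T_v}\in\ZZ^k$ satisfy the relations $\la_\rho$. If $\ep$ is the joint profile of $b_1,\dots,b_k$, the classes $b_{T_v}$ therefore satisfy them too. Those with $v$ auxiliary have reduced degree zero, so they vanish. Hence $c_j=b_{T_{\xi_j}}$ is a solution.

Conversely, let $(c_j)$ be a solution, and let $\Gamma\subset\ZZ^k$ be generated by the $1_{T_v}$. By Lemma~\ref{lem:01}, every integer relation among the $1_{T_v}$ is a rational combination of the $\la_\rho$. It is an integer combination, as one sees from the coefficients of the $\xi^+_{\rho1}$. So there is a homomorphism $\Gamma\to\Jac(B)$ sending $1_{T_{\xi_j}}$ to $c_j$ and the other generators to zero. Since $\Jac(B)$ is divisible, it extends to $\theta_0:\ZZ^k\to\Jac(B)$.

Let $\overline\Gamma$ be the saturation of $\Gamma$. If $T\notin\mathcal D$ is nonempty, then $1_T\notin\overline\Gamma$ by Lemma~\ref{lem:01}. Evaluation at $1_T$ thus maps the abelian variety $\Hom(\ZZ^k/\overline\Gamma,\Jac(B))$ onto $\Jac(B)$. For a general element $\theta$ of this variety, $(\theta_0+\theta)(1_T)$ has reduced degree $\ga$ for all such $T$. The images of the standard basis vectors of $\ZZ^k$ under $\theta_0+\theta$ then have joint profile $\ep$.
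\end{proof}

\begin{ex}
The relations $c_j=jc_1$, for $j<N$, embed the problem of realizing truncated multiplication profiles from \cite{CPZ} into Hurwitz's problem, in a multiplicity that depends only on $N$.
\end{ex}

\section{Polynomial equations in hyperelliptic Jacobians}\label{sec:equations}

\subsection{Monic polynomials}

\begin{defn}
A {\it monic problem} is a finite list of conditions on unknown monic polynomials $u_j\in\CC[t]$ of prescribed degrees $d_j$, each of one of the following kinds:
\begin{itemize}
\item[(M)] $u_iu_j=u_l$;
\item[(C)] $\gcd(u_i,u_j)=1$;
\item[(D)] $u_i,u_j,u_l$ are pairwise coprime and linearly dependent over $\CC$.
\end{itemize}
The degree vector $d$ is {\it admissible} if $d_i+d_j=d_l$ in each condition (M), and $d_i=d_j=d_l\ge2$ in each condition (D).
\end{defn}

\begin{prop}\label{prop:monic}
For each monic problem there are a profile problem and an integral affine map $d\mapsto(\ga;e)$ such that, for admissible $d$, the first is solvable for $d$ if and only if the second is solvable for $(\ga;e)$.
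\end{prop}

\begin{proof}
Let $\nu$ be the number of conditions (D), and put $\Delta=1+\sum d_j$ and $\ga=3(\nu+1)\Delta$. For each $u_j$ we take a class $c_j$ of reduced degree $d_j$, with reduced divisor $U_j$; its polynomial will be $u_j$. By Lemma~\ref{lem:reduced}, condition (M) is implied by $c_i+c_j=c_l$. Condition (C), and the coprimality in (D), are expressed by introducing classes $c_i\pm c_j$ of reduced degree $d_i+d_j$.

Consider a condition (D), on unknowns $u_1,u_2,u_3$ of degree $D$, say. We denote classes by their reduced divisors. Introduce $H$ of reduced degree $\ga-D$ and $R_1,R_2,R_3$ of reduced degree $\ga+1-D$, subject to
\begin{equation}\label{eq:gate}
H+U_j+U_l+R_i\sim(2\ga+1)q\qquad\text{for }\{i,j,l\}=\{1,2,3\}.
\end{equation}
Introduce also a class $P$ of reduced degree $1$. Require the difference of the classes $U_3$ and $P$ to have reduced degree $D-1$, and that of $R_3$ and $P$ to have reduced degree $\ga+2-D$. By Lemma~\ref{lem:reduced}(2), these requirements force $P\in U_3$ and $P\notin R_3$. They hold for any such point $P$ that is not a Weierstrass point.

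\medskip
{\it Suppose the profile problem has a solution.} The left side of \eqref{eq:gate} is the divisor of zeros of a function $y-b_i$ with $\deg b_i\le\ga$. The polynomial $b_j-b_l$ vanishes on the semi-reduced divisor $H+U_i$, which has degree $\ga$. Writing $h$ for the polynomial of $H$, we get
\[
b_2-b_3=\la_1hu_1,\qquad b_3-b_1=\la_2hu_2,\qquad b_1-b_2=\la_3hu_3
\]
with $\la_i\in\CC$. Hence $\sum\la_iu_i=0$. If $\la_1=0$, then $U_2+R_3=U_3+R_2$. This is impossible, since $P$ lies in $U_3$ but in neither $U_2$ nor $R_3$. So (D) holds.

\medskip
{\it Suppose the monic problem has a solution.} We construct $B$ by interpolation. Let $u$ be the product of all the $u_j$. Choose monic polynomials $h_0$ of degree $\ga-3\Delta$, and $h_\sigma$ of degree $3\Delta-D$ for each condition $\sigma$ of type (D) and degree $D$. We take them squarefree, coprime to one another and coprime to $u$.

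For such a condition $\sigma$, write $\sum\la_iu_i=0$. All $\la_i$ are nonzero, by coprimality. Choose $a_1,a_2,a_3$ of degree at most $D$ with
\[
a_2-a_3=\la_1u_1,\qquad a_3-a_1=\la_2u_2,\qquad a_1-a_2=\la_3u_3 .
\]
The Chinese remainder theorem provides $w$ with $w\equiv a_i\pmod{u_ju_l}$ for $\{i,j,l\}=\{1,2,3\}$. Choose $\beta_\sigma\equiv1-h_\sigma w\pmod{u_1u_2u_3}$ of degree at most $3D$. Adding a general scalar multiple of $u_1u_2u_3$, we may assume that $\beta_\sigma$ is coprime to $h_\sigma$.

Put $G=u\prod_\sigma h_\sigma$, so that $\deg G\le\ga$. Choose $\eta\in\CC[t]$ with
\[
\eta\equiv h_0\pmod u,\qquad \eta\equiv h_0\beta_\sigma\pmod{h_\sigma}\quad\text{for all }\sigma.
\]
Then $\eta$ is coprime to $G$. Take a monic $\varphi_1$ of degree $\ga+1+3\Delta$ with $h_0\varphi_1\equiv\eta^2\pmod G$. As $\varphi_1$ is coprime to $G$, after adding a general scalar multiple of $G$ it is squarefree and coprime to $h_0$. Let $B$ be the curve $y^2=h_0\varphi_1$.

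Lift each root $t_0$ of $G$ to the point $(t_0,\eta(t_0))$, which is not a Weierstrass point. Every divisor of the polynomial $G$ then lifts to a semi-reduced divisor, along which $y-\eta$ vanishes. Let $U_j$ and $H_\sigma$ be the lifts of $u_j$ and $h_\sigma$. The requirements attached to (M) and to coprimality hold.

For a condition $\sigma$ of type (D), let $H$ be the sum of $H_\sigma$ and the Weierstrass points over the roots of $h_0$. It is reduced of degree $\ga-D$. Set $b_i=h_0(\beta_\sigma+h_\sigma a_i)$, which has degree at most $\ga$. Then $b_i\equiv0$ modulo $h_0$, while $b_i\equiv\eta$ modulo both $h_\sigma$ and $u_ju_l$. So $y-b_i$ vanishes on $H+U_j+U_l$. By Lemma~\ref{lem:reduced}(4), its remaining zeros form a reduced divisor $R_i$ of degree $\ga+1-D$. This gives \eqref{eq:gate}. Finally, take any $P\in U_3$. The function $y-b_1$ vanishes at $P$, and $b_3-b_1=\la_2h_0h_\sigma u_2$ does not. Hence $P\notin R_3$.
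\end{proof}

\subsection{Rational functions}
Condition (D) gives no control over the coefficients of the dependence. We regain control by means of parallelograms.

Consider a monic problem with a distinguished unknown $\ell$ of degree $1$. By a {\it normalized unknown} we mean an unknown required to be coprime to $\ell$, and then rescaled to take the value $1$ at the root of $\ell$. Products of normalized unknowns are normalized. Let $F,F'$ be normalized of degree $D\ge2$, and let $V$ be a multiple of $\ell$ of degree $D$. Evaluating at the root of $\ell$ shows that (D) for $F,F',V$ says precisely
\[
\gcd(F,F')=1\quad\text{and}\quad F-F'\in\CC^*V .
\]
We abbreviate this as $F\sim_VF'$.

\begin{lem}\label{lem:parallel}
Let $F_1,\dots,F_4$ be normalized unknowns of degree $D\ge2$. There is a list of further unknowns and conditions, independent of $D$ and with degrees affine in $D$, that implies $F_1-F_2=F_3-F_4$. It can be satisfied whenever this equation holds and the $F_i$ are congruent modulo $\ell^2$.
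\end{lem}

\begin{proof}
Use a $3\times3$ array $X_{ab}$, $0\le a,b\le2$, of normalized unknowns of degree $D$, with corners $X_{00}=F_1$, $X_{02}=F_2$, $X_{20}=F_3$ and $X_{22}=F_4$. Take further unknowns $V_0,V_1$ of the form $\ell W$ with $W$ coprime to $\ell$, and $V_0',V_1'$ of the form $\ell^2W'$. Require
\[
X_{ab}\sim_{V_a}X_{a+1,b}\quad(a\le1),\qquad X_{ab}\sim_{V_b'}X_{a,b+1}\quad(b\le1).
\]
Then $X_{ab}-X_{a+1,b}-X_{a,b+1}+X_{a+1,b+1}$ is a scalar multiple of both $V_a$ and $V_b'$, so it is zero. Summing over $a,b\in\{0,1\}$ gives the equation.

Conversely, take $X_{ab}=F_1+p_a+p'_b$, where $p_0=p_0'=0$, $p_2=F_3-F_1$ and $p_2'=F_2-F_1$. Here $p_1$ and $p_1'$ are general multiples of $\ell$ and $\ell^2$, respectively, of degree $D$. All entries, and all differences of adjacent entries, then have degree $D$. The differences $p_{a+1}-p_a$ are divisible by $\ell$ exactly once, and the $p'_{b+1}-p'_b$ are divisible by $\ell^2$. In each adjacent pair, one entry does not involve the general polynomial that occurs in the difference. Since that entry is prime to $\ell$, it is coprime to the difference.
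\end{proof}

\begin{thm}\label{thm:universal}
Let $\Sigma$ be a finite system of polynomial equations with integer coefficients in unknowns $f_1,\dots,f_s$, and let $r\le s$. There is a linear family $(\sS_{d,b})$, indexed by $(d,b)\in\NN^r\times\NN$, with the following properties.
\begin{enumerate}
\item If $\sS_{d,b}$ is a Weierstrass semigroup, then $\Sigma$ has a solution in $\CC(t)$ with $f_i\ne0$ and $\deg f_i=d_i$ for $i\le r$.
\item If there is such a solution with $\deg f_i\le b$ for all $i\le s$, then $\sS_{d,b}$ is a Weierstrass semigroup.
\end{enumerate}
Each Weierstrass semigroup in the family is realized as in Theorem~\ref{thm:tower}(3).
\end{thm}

\begin{proof}
Adding unknowns and replacing $b$ by a fixed multiple, we may assume that every equation has the form $f_i=1$, $f_i+f_j=f_l$ or $f_if_j=f_l$. We may also prescribe $\deg f_i^2=2d_i$ in place of $\deg f_i=d_i$. So it suffices to treat even $d_i$ and $b$. The data to which we apply Theorem~\ref{thm:mask} will then be affine in $(d,b)$ and constant modulo $2$, and the resulting family will be linear. By Proposition~\ref{prop:monic}, it remains to produce a monic problem, with admissible degrees affine in $(d,b)$, whose solvability satisfies (1) and (2).

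Put $D=sb+2$. Take normalized unknowns $G,F_0,\dots,F_s$ of degree $D$. We intend that
\begin{equation}\label{eq:intended}
f_i=\frac{F_i-G}{F_0-G}.
\end{equation}
Using Lemma~\ref{lem:parallel}, we impose $F_i-F_0=G-G$ for each equation $f_i=1$, and $F_l-F_i=F_j-G$ for each equation $f_i+f_j=f_l$. For $f_if_j=f_l$, we introduce normalized unknowns $F',F''$ of degree $D$ and impose
\[
F'-F_i=F_j-G,\qquad F''-F_l=F_0-G,\qquad F_iF_j-GF'=F_lF_0-GF''.
\]
The last is an instance of the lemma in degree $2D$. Given the first two, it says that $(F_i-G)(F_j-G)=(F_l-G)(F_0-G)$. Finally, for $0\le i\le r$ we take $W_i$ of degree $sb$ with $F_i\sim_{\ell^2W_i}G$. For $1\le i\le r$ we take coprime $u_i,v_i$ of degree $d_i$ with $W_iv_i=W_0u_i$.

In any solution of this monic problem $F_0\ne G$. The functions \eqref{eq:intended} solve $\Sigma$, and $f_i\in\CC^*u_i/v_i$ for $i\le r$. This gives (1).

For (2), change $t$ by a M\"obius transformation so that every $f_i$ is finite at $\infty$, and nonzero there for $i\le r$. Choose a common denominator $A_0$ of degree exactly $sb$, and put $A_i=f_iA_0$. Then $\deg A_i\le sb$, with equality for $i\le r$. Take $\ell=t$, let $G$ be general of degree $D$ with $G(0)=1$, and set $F_i=G+t^2A_i$. All the $F_i$, $F'$ and $F''$ have degree $D$ and are congruent to $G$ modulo $t^2$. Their products are congruent to $G^2$. So Lemma~\ref{lem:parallel} applies in each instance. The remaining conditions hold with $W_i$ the monic multiple of $A_i$, and with $u_i,v_i$ the monic numerator and denominator of $f_i$.
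\end{proof}

\section{Computing with rational functions of prescribed degree}\label{sec:computation}

In this section $n\in\NN^r$ is a parameter. A {\it system} is a finite set of polynomial equations with integer coefficients, in unknown elements of $\CC(t)$, together with finitely many requirements of the form ``$f\ne0$ and $\deg f=\la(n)$''. Each $\la$ is an affine function with coefficients in $\NN$.

\begin{thm}\label{thm:computation}
Let $A\subset\NN^r$ be as in Theorem~\ref{thm:main1}. There is a system that has no solution when $n\notin A$, and has a solution with all degrees $O(\|n\|)$ when $n\in A$.
\end{thm}

\subsection{Expressible conditions}
We call a condition {\it expressible} if, for every positive integer $c$, there is a system, possibly involving further unknowns, with two properties.
\begin{itemize}
\item Every solution satisfies the condition.
\item Suppose the condition holds, the functions named in it have degree at most $c\|n\|$, and the integers named in it have square at most $c\|n\|$. Then the further unknowns can be chosen with degrees $O(\|n\|)$.
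\end{itemize}

We fix an unknown $x$ with $\deg x=1$ and use it as a coordinate, so that $\CC(t)=\CC(x)$. We write $f\preceq g$ if $(f)_\infty\le(g)_\infty$. Let $E$ be the elliptic curve
\[
y^2=x^3+x+1,
\]
with origin $O$. Its $j$-invariant $6912/31$ is not integral, so it has no complex multiplication. The point $Q_0=(0,1)$ has infinite order by the Nagell--Lutz theorem, because $[2]Q_0=(\frac14,-\frac98)$. For $k\ne0$ we write $[k](x,y)=(X_k(x),yY_k(x))$. Then $\deg X_k=k^2$ and $\deg Y_k=O(k^2)$.

\begin{lem}\label{lem:express}
The following conditions are expressible:
\begin{enumerate}
\item $f\in\CC$, and any condition on constants that is constructible over $\QQ$;
\item $f\preceq g$;
\item $f$ and $g$ have no common pole;
\item $f$ is regular at $x=a$ with value $b$, where $a,b\in\CC$; likewise at $x=\infty$;
\item $\deg f_1+\dots+\deg f_i=\deg g_1+\dots+\deg g_j$;
\item $k$ is a nonzero integer and $(X,Y)=(X_k,Y_k)$;
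\item $k$ is an integer; $k$ is a nonnegative integer;
\item the constant $\nu$ is equal to $\deg f$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A constant is a difference of two nonzero functions of degree zero. Inequations are expressed by inverses, and disjunctions by products.

\smallskip
(2) Put $M=c\|n\|$. We require
\[
f=a_1+b_1(g+\la)=a_2+b_2(g+\la),\qquad\la\in\CC,
\]
where the $a_i,b_i$ have degree $M$, and each of $a_1+a_2$, $a_1+b_2$, $b_1+a_2$, $b_1+b_2$ has degree $2M$. Then the poles of $a_1,b_1$ are disjoint from those of $a_2,b_2$. At each point one of the two expressions has regular coefficients, so $f\preceq g$.

Conversely, suppose $f\preceq g$, and choose $\la$ with $g+\la\ne0$. Let $V$ be a general effective divisor of degree $M$ on $\mathbb P^1$, and write $L(\cdot)$ for Riemann--Roch spaces. The map
\[
L(V)^2\to L(V+(g)_\infty),\qquad(a,b)\mapsto a+b(g+\la),
\]
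has kernel isomorphic to $L(V-(g)_\infty)$, so it is surjective by a dimension count. Since $M\ge\deg g$, both components of a general element of the kernel have polar divisor $V$. The same then holds for a general preimage of $f$. Do this for two disjoint choices of $V$.

\smallskip
(3) This is equivalent to $fg\preceq f+g$.

\smallskip
(4) Require $f=b+(x-a)h$, where $h$ and $1/(x-a)$ have no common pole. At infinity, use $1/x$ in place of $x$.

\smallskip
(5) Put $f'_a=1/(f_a-\alpha_a)$ and $g'_b=1/(g_b-\beta_b)$, with unknown constants $\alpha_a,\beta_b$. Require that these functions and one further unknown $h$ have pairwise disjoint poles, and that $h+\sum f_a'$ and $h+\sum g_b'$ both have degree $M$. Here $M$ is a sufficiently large multiple of $\|n\|$. Degrees of functions with disjoint poles add, so this implies the equality. If the equality holds, general constants and a general $h$ of the appropriate degree satisfy the requirements.

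\smallskip
(6) Following Denef \cite{De}, require
\[
(x^3+x+1)Y^2=X^3+X+1,\qquad x\preceq X .
\]
Then $(x,y)\mapsto(X,yY)$ is a nonconstant map $E\to E$ that fixes $O$, so it is multiplication by a nonzero integer. That integer is the value of $X/(xY)$ at $x=\infty$, as the local parameter $x/y$ at $O$ shows.

\smallskip
(7) Use differences of nonzero integers, and sums of four squares.

\smallskip
(8) By Gauss's three-square theorem, $8\deg f+3$ is a sum of three odd squares. Require nonzero integers $k_1,k_2,k_3$ with
\[
8\nu+3=k_1^2+k_2^2+k_3^2,\qquad 8\deg f+3\deg x=\deg X_{k_1}+\deg X_{k_2}+\deg X_{k_3}.\qedhere
\]
\end{proof}

\subsection{Tilings of torsion points}
A {\it tile set} is a finite set $\cT$, each of whose elements has a north, a south, an east and a west color. Let $P,P'\in E[k]$. A {\it $(P,P')$-tiling} assigns a tile to each $R\in E[k]$, in such a way that the east color at $R$ is the west color at $R+P$, and the north color at $R$ is the south color at $R+P'$. For $\cT'\subset\cT$, let $Z(\cT')$ be the set of points that carry a tile from $\cT'$.

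We will store a subset $Z\subset E[k]$ as the function
\[
\Phi_Z(z)=\sum_{R\in Z}x(z-R)
\]
on $E$. Polynomial equations do not allow us to translate the argument of an unknown function. The following lemma, proved in Appendix~\ref{app:height}, lets us compare a function with a translate by evaluating at two points.

\begin{lem}\label{lem:test}
There is a positive integer $c_0$ with the following property. Let $k\ge1$, let $Q=[c_0k]Q_0$, and let $Z,Z'\subset E[k]$. If $\Phi_Z(Q)-\Phi_Z(Q_0)=\Phi_{Z'}(Q)-\Phi_{Z'}(Q_0)$, then $Z=Z'$.
\end{lem}

\begin{prop}\label{prop:tiling}
Fix a tile set $\cT$. It is expressible that $k$ is a positive integer, that $P,P'\in E[k]$, and that there is a $(P,P')$-tiling satisfying a given finite list of requirements of these kinds:
\begin{itemize}
\item[(a)] $Z(\cT')=\{O\}$, or $Z(\cT')=\{[j]P\}$ for a named positive integer $j$;
\item[(b)] $Z(\cT')$ is stable under negation and has exactly $2k-1$ elements.
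\end{itemize}
\end{prop}

\begin{proof}
We represent points of $E$ by their projective coordinates; the group law is constructible. By Lemma~\ref{lem:express}(4) and (6), we can compute $[j]R$ for any integer $j\ne0$ and any non-torsion point $R$. In particular we can compute $Q$. We express $P\in E[k]$ by $[k](Q_0+P)=[k]Q_0$, and we obtain $[j]P$ as $[j](Q_0+P)-[j]Q_0$.

We represent a function $F=F^++yF^-$ on $E$ by the pair $F^\pm\in\CC(x)$. The polar divisor of $X_k$ on $E$ is $2E[k]$. It is stable under negation, so it bounds the poles of $F$ if and only if
\[
F^+\preceq X_k\quad\text{and}\quad(x^3+x+1)(F^-)^2\preceq X_k^2 .
\]
We write $F\preceq X_k$ in this case. It implies that $F^\pm$ have degree $O(k^2)$, and that $F$ can be evaluated at non-torsion points by Lemma~\ref{lem:express}(4).

Take unknown functions $F_\tau$ on $E$, for $\tau\in\cT$, subject to
\begin{equation}\label{eq:partition}
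\sum_\tau F_\tau=k^2X_k,\qquad F_\tau\preceq X_k,\qquad F_\tau F_{\tau'}\preceq X_k\quad(\tau\ne\tau').
\end{equation}
At each $R\in E[k]$ some $F_\tau$ has a double pole, and then all the others are regular. The Laurent expansion of the Weierstrass function shows that $k^2X_k(z)-x(z-R)$ is regular at $R$. So there is a partition $E[k]=\bigsqcup_\tau Z_\tau$ with $F_\tau=\Phi_{Z_\tau}+\text{constant}$. Conversely, each partition arises from a solution of \eqref{eq:partition}.

For each $\cT'$, the sum of the $F_\tau$ with $\tau\in\cT'$ equals $\Phi_{Z(\cT')}$ up to a constant. Since $\Phi_{Z-P}(z)=\Phi_Z(z+P)$, Lemma~\ref{lem:test} shows that $Z(\cT')+P=Z(\cT'')$ if and only if
\[
\Phi_{Z(\cT')}(Q)-\Phi_{Z(\cT')}(Q_0)=\Phi_{Z(\cT'')}(Q+P)-\Phi_{Z(\cT'')}(Q_0+P).
\]
This condition is insensitive to the constants, so it is expressible. The matching rules amount to one such condition for each color and each of $P,P'$. Requirement (a) is expressed in the same way, using $\Phi_{\{R\}}(z)=x(z-R)$. For (b), let $F$ be the sum of the $F_\tau$ with $\tau\in\cT'$, and require $F^-=0$ and $\deg F^+=2k-1$ by Lemma~\ref{lem:express}(8).
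\end{proof}

A tiling detects $j$ only modulo the order of $P$. We use aperiodic tiles to force this order to be large.

\begin{lem}\label{lem:order}
There are a tile set and a subset $\cT'$ of it with the following property. If there is a $(P,P')$-tiling satisfying {\rm(b)}, then $\ord(P)\ord(P')>k/2$. Such a tiling exists whenever $P,P'$ is a basis of $E[k]$.
\end{lem}

\begin{proof}
By Berger's theorem \cite{Be}, some tile set tiles $\ZZ^2$ but admits no doubly periodic tiling. Adjoin a set $\cT'$ of new tiles, one for each quadruple of colors. The restriction of a $(P,P')$-tiling to a coset of $\langle P,P'\rangle$ lifts to a doubly periodic tiling of $\ZZ^2$. So every coset meets $Z(\cT')$, and $k^2/|\langle P,P'\rangle|\le2k-1$. This proves the inequality.

If $P,P'$ is a basis, place a $(k-1)\times(k-1)$ patch of the original tiles on the complement of $\langle P\rangle\cup\langle P'\rangle$. Fill the remaining $2k-1$ points with new tiles.
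\end{proof}

We consider nondeterministic machines with a single one-sided tape. Their input is a tuple of positive integers $j_1,\dots,j_s$, given by placing a mark of the $i$th kind in cell $j_i$. The next lemma is the standard simulation of such machines; Appendix~\ref{app:tiles} gives the details.

\begin{lem}\label{lem:machine}
For each such machine there is a tile set with subsets $\cT_0,\dots,\cT_s$ having the following property. Suppose $0<j_i<\ord(P)$ for all $i$, and consider $(P,P')$-tilings with $Z(\cT_0)=\{O\}$ and $Z(\cT_i)=\{[j_i]P\}$. If one exists, then the machine accepts $(j_1,\dots,j_s)$. If the machine accepts within $k-2$ steps and $P,P'$ is a basis of $E[k]$, then one exists.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:computation}]
We pass $n$ to a machine through its digits in a base $w$ close to $\|n\|^{1/5}$. Let $\mathcal M$ be a one-tape machine with inputs $w$ and $j_{ia}$, for $1\le i\le r$ and $0\le a\le4$. It converts these to binary, computes the numbers $\sum_a(j_{ia}-1)w^a$, and runs the given machine for $A$ on the result. Conversion takes time quadratic in the largest input. Simulating a multi-tape machine on one tape at most squares its running time, up to a constant.

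Take unknowns $f_i$ with $\deg f_i=n_i$. By Lemma~\ref{lem:express}(8), the numbers $n_i$ are then available as constants. Our system expresses the existence of positive integers $k,w,j_{ia}$ and points $P,P'\in E[k]$ such that:
\begin{enumerate}
\item $n_i=\sum_a(j_{ia}-1)w^a$ for each $i$;
\item $k>2w^2$ and $k>2j_{ia}^2$ for all $i,a$;
\item there is a $(P,P')$-tiling as in Lemma~\ref{lem:order};
\item there are both a $(P,P')$-tiling and a $(P',P)$-tiling as in Lemma~\ref{lem:machine}, for $\mathcal M$ and these inputs.
\end{enumerate}

Suppose the system has a solution. By (2) and (3), one of $P,P'$ has order greater than all the inputs. The corresponding tiling in (4) shows that $\mathcal M$ accepts, and (1) gives $n\in A$.

Suppose $n\in A$. Let $w=\lceil\|n\|^{1/5}\rceil$, and let the $j_{ia}-1$ be the digits of $n_i$ in base $w$. Then $\mathcal M$ accepts in $O(\|n\|^{1/2})$ steps. Take $k=\lceil c\|n\|^{1/2}\rceil$ for a large constant $c$, and let $P,P'$ be a basis of $E[k]$. Conditions (1)--(4) hold. All named integers have square $O(\|n\|)$, so the system has a solution with all degrees $O(\|n\|)$.
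\end{proof}

\section{Proofs of the main theorems}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Apply Theorem~\ref{thm:universal} to the system of Theorem~\ref{thm:computation}. Let $d$ be the vector of prescribed degrees $\la(n)$, and let $b$ be a sufficiently large multiple of $\|n\|$. Both are affine in $n$, so $\sS_n=\sS_{d,b}$ is a linear family. If $\sS_n$ is a Weierstrass semigroup, then the system has a solution, so $n\in A$. If $n\in A$, then it has a solution with all degrees at most $b$, so $\sS_n$ is a Weierstrass semigroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Encode one-tape nondeterministic machines by integers $e$, in a standard way that allows codes to be padded to any greater length. Let $A_0\subset\NN^2$ consist of the pairs $(e,n)$ such that $e$ encodes a machine accepting the binary input $n$ within $(1+e+n)^{1/10}$ steps. A universal machine accepts $A_0$ in time $O((1+e+n)^{1/4})$. Let $(\sS_{e,n})$ be the linear family attached to $A_0$ by Theorem~\ref{thm:main1}. Item (4) holds by the last assertion of Theorem~\ref{thm:universal}.

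\smallskip
(1) Take a polynomial-time nondeterministic machine for $A$. If its code $e$ is padded sufficiently, then for every $n$ the running time is at most $(1+e+n)^{1/10}$. So $(e,n)\in A_0$ if and only if $n\in A$.

\smallskip
(2) Suppose a language is accepted by a one-tape nondeterministic machine in time $2^{p(l)}$ on words of length $l$, where $p$ is a polynomial. Send a word to the pair $(e,n)$, where $n$ encodes the word and $e$ is a code of the machine padded to length $O(p(l))$, with $e\ge2^{10p(l)}$. The word is in the language if and only if $\sS_{e,n}$ is a Weierstrass semigroup. The standard basis of $\sS_{e,n}$ is affine in $(e,n)$, so it is computed in polynomial time. This proves $\NEXP$-hardness.

The nondeterministic time hierarchy theorem gives $\NP\ne\NEXP$, so the problem is not in $\NP$. If it were in $\mathsf{coNP}$, then $\NP\subset\NEXP\subset\mathsf{coNP}$. This would give $\NP=\mathsf{coNP}$ and the same contradiction. For the last assertion, use the deterministic time hierarchy theorem to choose a language decidable in time $2^{O(l)}$ but not in time $O(2^l)$. The reduction produces semigroups of genus $2^{O(l)}$. An algorithm running in time $O(g^c)$, with $c$ small enough, would decide this language in time $O(2^l)$.

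\smallskip
(3) Given a Turing machine, we can compute a code $e$ for a machine that erases its input, simulates the given one on an empty tape, and accepts if that one halts. Then $(e,n)\in A_0$ for some $n$ if and only if the given machine halts.
\end{proof}

\begin{rem}
Our $m$ is a very large power of two. It may be replaced by any larger power of two, by adjoining indices that lie in no $T_v$ in the proof of Theorem~\ref{thm:mask}. We do not know the least multiplicity for which Theorem~\ref{thm:main2} holds, and our method says nothing about prime multiplicities. The cyclic covers in Theorem~\ref{thm:tower} are not totally ramified at all their branch points. We therefore make no claim about the narrower class of covers with reduced branch divisor, on which \cite{CPZ} concentrates.
\end{rem}

\appendix

\section{A height estimate}\label{app:height}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
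Let $h$ be the absolute logarithmic Weil height, and $\hat h$ the canonical height on $E$. Then $h(x(R))=2\hat h(R)+O(1)$ for $R\in E(\overline\QQ)\setminus\{O\}$ \cite[Thm.~VIII.9.3]{Si}. All implied constants below are absolute.

Suppose $Z\ne Z'$, and let $\nu=1_Z-1_{Z'}$. The function
\[
\Psi(z)=\sum_{R\in E[k]}\nu(R)\big(x(z-R)-x(Q_0-R)\big)
\]
has a pole, so it is nonzero. By hypothesis it vanishes at $Q$. For $R=(x_R,y_R)\ne O$ and $z=(x,y)$, the addition law reads
\[
x(z-R)=\frac{(xx_R+1)(x+x_R)+2+2yy_R}{(x-x_R)^2}.
\]
Hence $\Psi\cdot\prod_{R\ne O}(x-x_R)^2=\alpha(x)+\beta(x)y$ for polynomials $\alpha,\beta$. So $x(Q)$ is a root of the nonzero polynomial $\alpha^2-(x^3+x+1)\beta^2$.

The coefficients of this polynomial are integer polynomials in the numbers $x_R$, $y_R$ and $x(Q_0-R)$, of which there are at most $3k^2$. They have degree at most $4$ in each of these numbers, and the absolute values of their own coefficients sum to $e^{O(k^2)}$. Each of the numbers has height $O(1)$, because $\hat h(R)=0$ and $\hat h(Q_0-R)=\hat h(Q_0)$. Estimating at each place, we find that the coefficient vector has projective height $O(k^2)$. A root of a nonzero polynomial has height at most that of the coefficient vector plus $\log2$. Therefore $h(x(Q))=O(k^2)$.

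On the other hand, $h(x(Q))=2c_0^2k^2\hat h(Q_0)+O(1)$, and $\hat h(Q_0)>0$. For large $c_0$ this is a contradiction, whatever the value of $k$.
\end{proof}

\section{Tiles from machines}\label{app:tiles}

\begin{proof}[Proof of Lemma~\ref{lem:machine}]
We may assume that the machine never moves left from cell $0$, and idles once it accepts. We first describe local rules for labelling the cells of a grid. A label consists of a tape symbol, two flags called {\it initial} and {\it wall}, and possibly a {\it head}. A head consists of a state and a choice of transition applicable to that state and symbol. The rules are as follows.
\begin{enumerate}
\item The flag {\it initial} is constant along rows, and the flag {\it wall} is constant along columns.
\item A cell with both flags holds the left-end symbol and a head in the starting state. Any other initial cell holds no head, and is blank apart from a possibly empty set of marks.
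\item No head moves left from a wall cell, or right into a wall cell.
\item A row that is not initial is obtained from the row below by performing the chosen transitions.
\item Every head immediately below an initial row is in an accepting state.
\end{enumerate}
Each rule concerns a window of width three and height two. Take as tiles the admissible windows, colored by their overlaps with their four neighbors. Tilings then correspond to admissible labellings. Let $\cT_0$ correspond to cells with both flags, and $\cT_i$ to initial cells that bear the $i$th mark.

Given a tiling as in the statement, lift it to $\ZZ^2$ by $(a,b)\mapsto[a]P+[b]P'$. Row $0$ is initial, and its walls are at the multiples of $\ord(P)$. Its cells $0\le a<\ord(P)$ display the starting configuration for the input $(j_1,\dots,j_s)$. By rules (3) and (4), the part of the grid above them records a computation until the next initial row. Such a row occurs, at height at most $\ord(P')$. By rule (5), the computation has accepted by then.

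Conversely, a computation that accepts within $k-2$ steps stays in the first $k-1$ cells. Write its first $k$ configurations in the rows of $(\ZZ/k)^2$, with row $0$ the only initial row and column $0$ the only wall. When $P,P'$ is a basis of $E[k]$, this is the required tiling.
\end{proof}

\begin{thebibliography}{CPZ}

\bibitem[AB]{AB} S. Arora and B. Barak, {\it Computational complexity: a modern approach}, Cambridge University Press, 2009.

\bibitem[Be]{Be} R. Berger, {\it The undecidability of the domino problem}, Mem. Amer. Math. Soc. {\bf 66} (1966).

\bibitem[Bu]{Bu} R.-O. Buchweitz, {\it On Zariski's criterion for equisingularity and non-smoothable monomial curves}, preprint, Universit\"at Hannover, 1980.

\bibitem[CPZ]{CPZ} E. Cotterill, N. Pflueger and N. Zhang, {\it Weierstrass semigroups from cyclic covers of hyperelliptic curves}, arXiv:2201.00033.

\bibitem[De]{De} J. Denef, {\it The Diophantine problem for polynomial rings and fields of rational functions}, Trans. Amer. Math. Soc. {\bf 242} (1978), 391--399.

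\bibitem[EH]{EH} D. Eisenbud and J. Harris, {\it Existence, decomposition, and limits of certain Weierstrass points}, Invent. Math. {\bf 87} (1987), 495--515.

\bibitem[ES]{ES} D. Eisenbud and F.-O. Schreyer, {\it Minimal non-Weierstrass semigroups}, arXiv:2603.00780.

\bibitem[GPV]{GPV} N. Garcia-Fritz, H. Pasten and X. Vidaux, {\it Effectivity for existence of rational points is undecidable}, preprint, 2023.

\bibitem[Hu]{Hu} A. Hurwitz, {\it \"Uber algebraische Gebilde mit eindeutigen Transformationen in sich}, Math. Ann. {\bf 41} (1893), 403--442.

\bibitem[JV]{JV} E. Jeandel and P. Vanier, {\it Characterizations of periods of multi-dimensional shifts}, Ergodic Theory Dynam. Systems {\bf 35} (2015), 431--460.

\bibitem[Ko1]{Ko1} J. Komeda, {\it On Weierstrass points whose first non-gaps are four}, J. Reine Angew. Math. {\bf 341} (1983), 68--86.

\bibitem[Ko2]{Ko2} J. Komeda, {\it On the existence of Weierstrass points whose first non-gaps are five}, Manuscripta Math. {\bf 76} (1992), 193--211.

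\bibitem[Ko3]{Ko3} J. Komeda, {\it Double coverings of curves and non-Weierstrass semigroups}, Comm. Algebra {\bf 41} (2013), 312--324.

\bibitem[Ma]{Ma} C. Maclachlan, {\it Weierstrass points on compact Riemann surfaces}, J. London Math. Soc. (2) {\bf 3} (1971), 722--724.

\bibitem[Mu]{Mu} D. Mumford, {\it Tata lectures on theta II}, Birkh\"auser, 1984.

\bibitem[Pf]{Pf} N. Pflueger, {\it On nonprimitive Weierstrass points}, Algebra Number Theory {\bf 12} (2018), 1923--1947.

\bibitem[Pi]{Pi} H. Pinkham, {\it Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque {\bf 20} (1974).

\bibitem[Si]{Si} J. H. Silverman, {\it The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.

\bibitem[St]{St} H. Stichtenoth, {\it Algebraic function fields and codes}, 2nd ed., Springer, 2009.

\bibitem[To1]{To1} F. Torres, {\it Weierstrass points and double coverings of curves, with application: symmetric numerical semigroups which cannot be realized as Weierstrass semigroups}, Manuscripta Math. {\bf 83} (1994), 39--58.

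\bibitem[To2]{To2} F. Torres, {\it On certain $N$-sheeted coverings of curves and numerical semigroups which cannot be realized as Weierstrass semigroups}, Comm. Algebra {\bf 23} (1995), 4211--4228.

\bibitem[Va]{Va} R. Vakil, {\it Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. {\bf 164} (2006), 569--590.

\bibitem[VV]{VV} R. Vakil and S. Vemulapalli, {\it Tschirnhausen bundles of covers of the projective line}, arXiv:2410.22531.

\end{thebibliography}

\end{document}
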